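\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\IC}{IC}

\title{On degenerate fibers of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\thanks{Mathematics Subject Classification 14J42, 14D06, 14D07, 57R20}

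\begin{abstract}
We ask how singular the fibers of a Lagrangian fibration on an irreducible holomorphic symplectic manifold of dimension $2n$ are forced to be. We prove that for every $j\le n/2$, fibers of unipotent rank at least $j$ occur in codimension at most $2j$. In particular, no such fibration is semistable once $n\geq2$. If the nonsemistable fibers over a general plane lie over ordinary cusps of the discriminant, then there are exactly $24(n+1)$ of them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A general elliptic K3 surface is semistable: its singular fibers are $24$ nodal curves. In higher dimension the role of elliptic K3 surfaces is played by Lagrangian fibrations $f\colon X\to\PP^n$ on irreducible holomorphic symplectic manifolds. By the recent solution of the SYZ conjecture, see P. Engel and M. Mauri \cite{EM26}, they exist in every deformation class with $b_2\geq5$.

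Their fibers are well understood in codimension one. J.-M. Hwang and K. Oguiso \cite{HO09} showed that the discriminant is a nonempty hypersurface and described the fibers over its general points. Multiple fibers do not occur there \cite{Kim26,KOS26,KV26}. J. Sawon computed the degree of the discriminant when these fibers are semistable \cite{Saw08}, and conjectured that they are semistable for a very general fibration \cite{Saw22}.

Here we consider the problem of which degenerations \emph{must} occur in higher codimension. The first case is whether $f$ can be semistable over all of $\PP^n$, as it can for $n=1$. There is no local obstruction, as products of elliptic K3 surfaces show.

The mixed Hodge structure on the first cohomology of a fiber $X_b$ defines its abelian, toric and unipotent ranks $a(b)$, $t(b)$ and $u(b)$, see Definition \ref{ranks}. They satisfy
\[
a(b)+t(b)+u(b)=n,\qquad b_1(X_b)=2n-t(b)-2u(b).
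\]
We call $X_b$ \emph{semistable} if $u(b)=0$. This is a weak requirement, which every semi-log canonical fiber satisfies. Let $\Delta$ be the hypersurface where $b_1(X_b)<2n$.

\begin{theo}\label{main}
Let $f\colon X\to\PP^n$ be a Lagrangian fibration on a projective irreducible holomorphic symplectic manifold, with $n\geq2$.
\begin{enumerate}
\item \emph{Theorem \ref{unipotent}.} For $1\le j\le n/2$, every linear subspace of dimension $2j$ contains a point $b$ with $u(b)\geq j$.
\item \emph{Theorem \ref{betti}.} For $1\le k\le n$, every linear subspace of dimension $k$ contains a point $b$ with $b_1(X_b)\le 2n-k$.
\item \emph{Theorem \ref{component}.} Every irreducible component of $\Delta$ contains a subvariety of dimension $n-2$ over which the fibers are not semistable.
\item \emph{Theorem \ref{count}.} Let $\Pi$ be a general plane. Suppose that every nonsemistable fiber over $\Pi$ lies over an ordinary cusp of the curve $D=\Delta\cap\Pi$. Then there are exactly $24(n+1)$ such fibers, and the degree $d$ and the class $d^*$ of $D$ satisfy
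\[
d+d^*=12(n+1).
\]
\end{enumerate}
\end{theo}

Nothing is assumed about the deformation type, the second Betti number or the polarization type. The case $k=1$ of (ii) corresponds to the theorem of Hwang and Oguiso. The whole of (ii) is an analogue of the theorem of T. Gaffney and R. Lazarsfeld \cite{GL80} on higher ramification of coverings of projective space.

Our method has a limit. It yields a fiber of abelian rank at most $\lceil n/2\rceil$, and it does not decide whether there is always one of abelian rank zero. We also do not prove Sawon's conjecture. Part (iii) shows that its analogue in codimension two fails for every fibration.

\medskip

Section \ref{sec:lagr} collects the facts on Lagrangian fibrations that we use. In section \ref{sec:ranks} we define the three ranks and compare the first cohomology of a fiber with the Hodge bundle.

Section \ref{sec:mumford} contains the main tool. For semistable families the Pontryagin classes of the Hodge bundle vanish, by the relation of D. Mumford \cite{Mum83}, see also \cite{EV02}. We show that the $j$-th class still vanishes wherever the unipotent rank is less than $j$. As in the vanishing theorem of R. Bott \cite{Bot70}, the proof uses a partially flat connection. The idea of patching connections along nested strata appears in the work of M. Goresky and W. Pardon \cite{GP02}.

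Parts (i) and (ii) are deduced in section \ref{sec:loci}. In section \ref{sec:cusps} we study the conormal bundle of the discriminant and prove (iii) and (iv).

\section{Lagrangian fibrations and their Hodge bundles}\label{sec:lagr}

In this section we fix the terminology and state two known results. All varieties are complex.

A simply connected projective manifold $X$ of dimension $2n$ is \emph{irreducible holomorphic symplectic} if $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. A \emph{Lagrangian fibration} is a surjective morphism with connected fibers from $X$ to a normal projective variety $B$ with $0<\dim B<2n$. By D. Matsushita \cite{Mat99,Mat00}, all fibers are Lagrangian of pure dimension $n$, and the smooth ones are abelian varieties.

We always take $B=\PP^n$. This holds whenever $B$ is smooth \cite{Hwa08}, and it holds in general by the recent preprint \cite{OAI26}. We write $B^\circ$ for the open set over which $f$ is smooth.

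For $b\in B^\circ$, a fixed ample class on $X$ identifies $H^1(X_b,\cO)$ with the Lie algebra of $X_b$. The form $\sigma$ identifies this Lie algebra with $T_b^*B$.

\begin{theo}[{\cite{Mat05}}]\label{mats}
This identification extends to an isomorphism $R^1f_*\cO_X\cong\Omega^1_{\PP^n}$.
\end{theo}

Under this isomorphism, local sections of $R^1f_*\RR$ over $B^\circ$ are mapped to real linear combinations of sections of the period lattice. These are closed one-forms, being the differentials of the action coordinates, see \cite{DM96}.

The restriction of $H^2(X,\RR)$ to a smooth fiber has rank one, see \cite{Mat16} and \cite[Lem. 4.4]{Wie16}. Together with the global invariant cycle theorem this gives the following.

\begin{prop}\label{rankone}
For $b\in B^\circ$, the space of monodromy invariants in $\bigwedge^2H^1(X_b,\RR)$ is one-dimensional.
\end{prop}

\section{Ranks of a degenerate fiber}\label{sec:ranks}

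This section and the next do not use the symplectic form. Let $f\colon X\to B$ be a surjective morphism with connected fibers between connected projective manifolds. Assume that all fibers have the same dimension $e$, so that $f$ is flat, and that
\[
\cV\coloneqq R^1f_*\cO_X
\]
is locally free. Denote its rank by $g$ and its fiber at $b$ by $\cV(b)$.

Put $\cI\coloneqq R^1f_*\RR$, with stalks $I_b=H^1(X_b,\RR)$, and let $\alpha\colon\cI\to\cV$ be the natural map. Over the smooth locus $\iota\colon B^\circ\hookrightarrow B$, the sheaf $\cI$ is a local system $V$ of rank $2g$. An ample class gives a flat symplectic form $\theta$ on $V$.

A real alternating form $\vartheta$ on a complex vector space is \emph{taming} if $\vartheta(\xi,i\xi)>0$ for all $\xi\neq0$. Taming forms are nondegenerate and form an open convex set. We fix the sign of $\theta$ so that it is taming under $\alpha\colon V_b\cong\cV(b)$.

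\begin{lem}\label{invariants}
We have $\cI=\iota_*V$.
\end{lem}

\begin{proof}
By the decomposition theorem \cite{BBD82}, $Rf_*\RR$ is a sum of complexes $\IC_Z(L)[-k]$. We normalize $\IC_Z(L)$ to be $L$ in degree zero at the general point of $Z$.

Suppose that $Z$ has codimension $c>0$. By Verdier duality there is also a summand with support $Z$ and shift $2e+2c-k$. The fibers have no cohomology above degree $2e$, hence $k\geq2c\geq2$. Such a summand does not contribute to $R^1f_*\RR$.

The summands with full support and $k\le1$ are $\RR_B$ and $\IC_B(V)[-1]$. The zeroth cohomology sheaf of $\IC_B(V)$ is $\iota_*V$.
\end{proof}

We therefore regard $I_b$ as the space of invariants of the local monodromy group in a nearby stalk of $V$, and we form $I_b^\perp$ there. For $b'$ close to $b$ we have $I_b\subset I_{b'}$. Since $X_b$ is projective, the mixed Hodge structure on $I_b$ has weights zero and one.

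\begin{lem}\label{radical}
The radical $I_b\cap I_b^\perp$ equals $W_0I_b$, and $\theta$ polarizes $\Gr^W_1I_b$.
\end{lem}

\begin{proof}
Choose an arc through $b$ whose punctured disc lies in $B^\circ$. After a base change its monodromy is unipotent, with logarithm $N$. The limit mixed Hodge structure has $W_0=\im N$ and $W_1=\ker N=W_0^\perp$, and $\theta$ polarizes $W_1/W_0$, see \cite{Sch73}.

The specialization map from $I_b$ to the limit factors through the cohomology of the central fiber of a semistable model. It is thus a morphism of mixed Hodge structures. It is injective by Lemma \ref{invariants}, and its image lies in $\ker N$. By strictness, $\Gr_1^WI_b$ is a Hodge substructure of $W_1/W_0$. Both assertions follow.
\end{proof}

\begin{defin}\label{ranks}
The \emph{abelian}, \emph{toric} and \emph{unipotent rank} of $X_b$ are
\[
a(b)\coloneqq\tfrac12\dim\Gr^W_1I_b,\qquad t(b)\coloneqq\dim W_0I_b,\qquad u(b)\coloneqq g-a(b)-t(b).
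\]
The fiber is \emph{semistable} if $u(b)=0$. We set $B_j\coloneqq\{b\in B\mid u(b)\geq j\}$.
\end{defin}

Lemma \ref{radical} gives
\begin{equation}\label{uformula}
2u(b)=\dim I_b^\perp/(I_b\cap I_b^\perp),
\end{equation}
which is the rank of $\theta$ on $I_b^\perp$. The function $u$ is constructible, and $I_{b'}^\perp\subset I_b^\perp$ for $b'$ near $b$. Hence $B_j$ is Zariski closed.

The next lemma says that $\theta$ has a nondegenerate extension from $I_b$ to $\cV(b)$, and that it can be chosen in a convex set.

\begin{lem}\label{local}
Let $b\in B$.
\begin{enumerate}
\item The map $\alpha\colon I_b\to\cV(b)$ is injective, and so is its complex linear extension to $W_0I_b\otimes\CC$.
\item There is a taming form $\vartheta$ on $\cV(b)$ with $\alpha^*\vartheta=\theta|_{I_b}$.
\item If $X_b$ is Du Bois, for instance semi-log canonical, then it is semistable.
\end{enumerate}
\end{lem}

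\begin{proof}
Put $Q\coloneqq(I_b\otimes\CC)/F^1$. The projection $I_b\otimes\CC\to Q$ factors through $H^1(X_b,\cO)$ by \cite{DB81}. We get a complex linear map $\cV(b)\to Q$ whose composition with $\alpha$ is the natural map. There is an exact sequence of complex vector spaces
\begin{equation}\label{Q}
0\longrightarrow W_0I_b\otimes\CC\longrightarrow Q\longrightarrow\Gr^W_1I_b\longrightarrow0,
\end{equation}
where the last term carries the complex structure given by its Hodge structure. This proves (i).

For (ii), let $\pi\colon\cV(b)\to\Gr_1^WI_b$ be the resulting surjection and let $K$ be its kernel. By (i), a real basis of $\alpha(W_0I_b)$ extends to a complex basis of $K$. The standard K\"ahler form $\kappa$ of this basis is taming on $K$ and vanishes on $\alpha(W_0I_b)$.

Choose a complement $I'$ of $W_0I_b$ in $I_b$. Then $\cV(b)=K\oplus\alpha(I')$ as real vector spaces. Let $p$ be the projection to $K$ and put
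\[
\vartheta\coloneqq\pi^*\theta+\varepsilon\,p^*\kappa .
\]
Since $p(\alpha(I_b))=\alpha(W_0I_b)$, we have $\alpha^*\vartheta=\theta|_{I_b}$. By Lemma \ref{radical}, the quadratic form $\pi^*\theta(\xi,i\xi)$ is positive semidefinite with null space $K$. The quadratic form $p^*\kappa(\xi,i\xi)$ is positive definite on $K$. Hence $\vartheta$ is taming for small $\varepsilon>0$.

If $X_b$ is Du Bois, then $H^1(X_b,\cO)=Q$ has dimension $a(b)+t(b)$. By semicontinuity this dimension is at least $g$, so $u(b)=0$. Semi-log canonical singularities are Du Bois by \cite[Cor. 6.32]{Kol13}.
\end{proof}

Let $\Delta\coloneqq\{b\mid\dim I_b<2g\}$. Local monodromy groups are generated by meridians, so $\Delta$ is the union of the prime divisors around which $V$ has nontrivial monodromy. The variation of Hodge structure extends over $B\setminus\Delta$.

\begin{lem}\label{canonical}
Let $h\colon Y\to B\setminus B_1$ be a holomorphic map from a manifold, such that $h^{-1}(\Delta)$ is a normal crossing divisor. Then $h^*V$ has unipotent local monodromy, and $h^*\cV$ is the quotient by $F^1$ of its Deligne canonical extension.
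\end{lem}

\begin{proof}
Let $y\in Y$ and $b=h(y)$. As $u(b)=0$, we have $I_b^\perp=W_0I_b\subset I_b$. Any element $T$ of the local monodromy group satisfies $\im(T-1)\subset I_b^\perp$, so it is unipotent.

Let $\Lambda\subset I_b$ be the preimage of a real Lagrangian subspace of $\Gr_1^WI_b$. It is isotropic of dimension $g$. By \eqref{Q}, the map $\Lambda\otimes\CC\to Q$ is an isomorphism. Hence a basis of $\Lambda$ gives a holomorphic frame of $\cV$ near $b$.

The elements of $\Lambda$ are invariant, so they are also sections of the canonical extension near $y$. In the limit mixed Hodge structure at $y$ we have $\Lambda\subset W_1$, and therefore $W_0\subset\Lambda^\perp=\Lambda$. The same argument shows that our basis gives a frame of the quotient by $F^1$. So the two extensions coincide.
\end{proof}

\section{Pontryagin classes of the Hodge bundle}\label{sec:mumford}

In this section we extend Mumford's relation to arbitrary fibers. We keep the assumptions of section \ref{sec:ranks} and write $p_j(\cV)$ for the Pontryagin classes of the underlying real vector bundle.

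\begin{theo}\label{mumford}
For every $j\geq1$, the class $p_j(\cV)$ restricts to zero in $H^{4j}(B\setminus B_j,\RR)$.
\end{theo}

\begin{proof}
Put $U\coloneqq B\setminus B_j$. We construct a real connection on $\cV|_U$ whose $j$-th Pontryagin form is identically zero.

\emph{Step 1: a nested cover.} Choose a finite triangulation of $B$ such that $\cI$ is constant on each open simplex. Then $U$ is a union of open simplices. From now on $s$ and $s'$ denote open simplices contained in $U$, and $s'<s$ means that $s'$ is a proper face of $s$.

The space $I_s$ of sections of $\cI$ over the open star of $s$ equals the stalk at any point of $s$. By Lemmas \ref{invariants} and \ref{local}(i), it embeds in $\cV(x)$ for every point $x$ of that star. We regard it as a space of sections of $\cV$.

Let $O_s$ be the open star of the barycenter of $s$ in the barycentric subdivision. It contains $s$ and lies in the open star of $s$. The sets $O_s$ form an open cover of $U$. If several of them have a common point, their simplices form a chain. For $s'<s$ we have $I_{s'}\subset I_s$ on $O_{s'}\cap O_s$.

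\emph{Step 2: a symplectic form.} Let $x\in O_s$. Extend a basis of $I_x$ to a smooth real frame of $\cV$ near $x$. Extend the form of Lemma \ref{local}(ii) with constant coefficients in this frame. It remains taming near $x$, and it restricts to the constant form $\theta$ on $I_s\subset I_x$. Both conditions are convex. A partition of unity therefore gives a smooth taming form $\vartheta_s$ on $\cV|_{O_s}$ which restricts to $\theta$ on $I_s$.

Choose a smooth partition of unity $(\rho_s)$ on $U$ subordinate to $(O_s)$ and set
\[
\vartheta\coloneqq\sum_s\rho_s\vartheta_s,\qquad
O'_s\coloneqq O_s\setminus\bigcup_{s'<s}\operatorname{supp}\rho_{s'} .
\]
The form $\vartheta$ is taming, hence symplectic on every fiber. The open sets $O'_s$ still cover $U$, since $x\in O'_s$ for the smallest $s$ with $x\in\operatorname{supp}\rho_s$. On $O'_s$ only simplices $s'\geq s$ contribute to $\vartheta$. Thus $\vartheta$ restricts to the constant form $\theta$ on $I_s$ over $O'_s$.

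\emph{Step 3: a connection.} Over $O'_s$, a basis of $I_s$ is pointwise independent and has constant Gram matrix for $\vartheta$. By the symplectic Gram--Schmidt process it extends locally to a smooth frame with constant Gram matrix. The connection for which this frame is parallel preserves $\vartheta$ and annihilates $I_s$. These conditions are again convex, so there is such a connection $\nabla_s$ on all of $O'_s$.

Choose a partition of unity $(\rho'_s)$ subordinate to $(O'_s)$ and set
\[
\nabla\coloneqq\sum_s\rho'_s\nabla_s .
\]
It preserves $\vartheta$. Given $x\in U$, let $s$ be the smallest simplex with $x\in\operatorname{supp}\rho'_s$. Every connection that contributes near $x$ annihilates $I_s$, and hence so does $\nabla$.

\emph{Step 4: the curvature.} Write $I\subset\cV(x)$ for the image of this space $I_s$. The curvature of $\nabla$ at $x$ takes values in the linear space
\[
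\mathfrak g\coloneqq\{A\in\mathfrak{sp}(\cV(x),\vartheta)\mid A(I)=0\}.
\]
An element $A\in\mathfrak g$ has image in $I^\perp$ and vanishes on $I\cap I^\perp$. Its nonzero eigenvalues are therefore eigenvalues of the induced map on $I^\perp/(I\cap I^\perp)$.

The dimension of this quotient depends only on $g$ and on the form $\vartheta|_I=\theta|_{I_s}$. By \eqref{uformula} it equals $2u(b)$ for $b\in s$, which is less than $2j$. So the polynomial $A\mapsto\operatorname{tr}\bigwedge^{2j}A$ vanishes on $\mathfrak g$, and so does its polarization. Up to a constant, this is the invariant polynomial that defines $p_j$. The $j$-th Pontryagin form of $\nabla$ thus vanishes at $x$.
\end{proof}

\section{Degeneracy loci of Lagrangian fibrations}\label{sec:loci}

We now prove the first two parts of Theorem \ref{main}. From here on $f\colon X\to B=\PP^n$ is a Lagrangian fibration with $n\geq2$. The assumptions of section \ref{sec:ranks} hold with $g=n$ and $\cV=\Omega^1_{\PP^n}$.

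\begin{theo}\label{unipotent}
For $1\le j\le n/2$, the locus $B_j$ meets every linear subspace of dimension $2j$. In particular it is nonempty and $\dim B_j\geq n-2j$.
\end{theo}

\begin{proof}
Let $h$ be the hyperplane class. By Theorem \ref{mats} and the Euler sequence,
\[
p_j(\cV)=\binom{n+1}{j}h^{2j}.
\]
This class is nonzero on every linear subspace of dimension $2j$. By Theorem \ref{mumford}, no such subspace lies in $B\setminus B_j$.
\end{proof}

Together with Lemma \ref{local}(iii), the case $j=1$ answers the first question of the introduction.

\begin{cor}
There is a subvariety of $\PP^n$ of dimension $n-2$ over which no fiber of $f$ is Du Bois. In particular, $f$ is not a family of semi-log canonical varieties.
\end{cor}

The rank one property of Proposition \ref{rankone} gives a statement in odd codimension as well.

\begin{theo}\label{betti}
For $1\le k\le n$, every linear subspace $P\subset\PP^n$ of dimension $k$ contains a point $b$ with $b_1(X_b)\le2n-k$.
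\end{theo}

\begin{proof}
Recall that $b_1(X_b)=2n-t(b)-2u(b)$. For even $k$ the claim follows from Theorem \ref{unipotent}. In particular the hypersurface $\Delta$ is nonempty, which gives the case $k=1$.

Let $k=2j+1$ with $j\geq1$. By Theorem \ref{unipotent}, the intersection $P\cap B_j$ contains an irreducible projective curve $C$. Suppose that the claim fails. Then $u=j$ and $t=0$ at all points of $C$. Thus the stalks of $\cI$ along $C$ have constant dimension $2n-2j$, and $\theta$ is nondegenerate on them.

The maps $I_b\to I_{b'}$ are injective, so $\cI|_C$ is a local system. It extends to a local subsystem $\cJ\subset\cI$ over a neighborhood $O$ of $C$ in $\PP^n$.

We use the connectedness theorem of Fulton and Hansen in the form due to P. Deligne \cite{Del81}, see also \cite{FL81}. It states that if $Z\subset\PP^n\times\PP^n$ is smooth, connected, locally closed and of dimension greater than $n$, then the diagonal has arbitrarily small neighborhoods $M$ such that $Z\cap M$ is connected and $\pi_1(Z\cap M)\to\pi_1(Z)$ is surjective.

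Take $Z=B^\circ\times C_{\mathrm{reg}}$. For small $M$, the first projection maps $Z\cap M$ into $O\cap B^\circ$. It follows that a stalk $\cJ_b\subset V_b$ is preserved by all of $\pi_1(B^\circ)$. Hence
\[
V_b=\cJ_b\oplus\cJ_b^\perp
\]
is a monodromy invariant decomposition into nonzero symplectic subspaces. Each summand gives an invariant element of $\bigwedge^2V_b$, and these two elements are independent. This contradicts Proposition \ref{rankone}.
\end{proof}

\begin{exam}
Theorem \ref{mumford} also applies directly to families of curves. Let $H$ be a base point free line bundle of degree $2g-2>0$ on a K3 surface $S$. The universal curve $\mathcal C\subset S\times|H|$ is smooth. Its ideal sequence identifies the first direct image of $\cO_{\mathcal C}$ with
\[
\ker\bigl(H^2(S,H^{-1})\otimes\cO(-1)\longrightarrow H^2(S,\cO_S)\otimes\cO\bigr)\cong\Omega^1_{\PP^g}.
\]
So $|H|$ contains a curve of unipotent rank at least $\lfloor g/2\rfloor$. For a reduced curve this rank is $\sum_p(\delta_p-r_p+1)$, where $r_p$ is the number of branches at $p$. For general $S$, curves with prescribed $A_k$-singularities were constructed by C. Galati and A. Knutsen \cite{GK14}. Here the singularities are not prescribed, but $S$ is arbitrary.
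\end{exam}

\section{Cusps of the discriminant}\label{sec:cusps}

In this section we locate and count the nonsemistable fibers in codimension two. We begin with the usual description of a semistable component of $\Delta$.

\begin{lem}\label{conormal}
Let $b$ be a general point of a component of $\Delta$, and suppose that $u(b)=0$. Then the local monodromy $T$ is a transvection. If $v$ spans $\im(T-1)$, then the one-form $\alpha(v)$ spans the conormal line of $\Delta$ at $b$.
\end{lem}

\begin{proof}
Put $N=T-1$. Its image is $I_b^\perp=W_0I_b$, and $N^2=0$. Let $z$ be a local equation of $\Delta$ and let $\gamma$ be a multivalued flat section of $V$. By Lemma \ref{canonical}, the form
\[
\beta\coloneqq\alpha(\gamma)-\frac{\log z}{2\pi i}\,\alpha(N\gamma)
\]
is holomorphic near $b$. The forms $\alpha(\gamma)$ and $\alpha(N\gamma)$ are closed, so
\[
d\beta=-\frac1{2\pi i}\,\frac{dz}{z}\wedge\alpha(N\gamma).
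\]
As $d\beta$ has no pole, $\alpha(N\gamma)$ is conormal to $\Delta$. By Lemma \ref{local}(i), the space $\im N\otimes\CC$ embeds in the conormal line. Hence $N$ has rank one.
\end{proof}

\begin{cor}
Suppose that $f$ is semistable in codimension one. For $1\le k\le n$, the points where $\Delta$ has multiplicity at least $k$ form a nonempty set of dimension at least $n-k$.
\end{cor}

\begin{proof}
At a point $b$ of multiplicity $m$, the local fundamental group of the complement is generated by $m$ meridians \cite{HL73}. They act by transvections, so $b_1(X_b)\geq2n-m$. Now apply Theorem \ref{betti}.
\end{proof}

Fix a general plane $\Pi\subset\PP^n$ and put $D\coloneqq\Delta\cap\Pi$. The plane is transversal to a Whitney stratification adapted to $\cI$. Thus the local monodromy groups at points of $\Pi$ can be computed inside $\Pi$.

Let $D_i$ be an irreducible component of $D$, with normalization $C_i$, degree $d_i$ and class $d_i^*$. The class is the degree of the dual curve, and is zero for a line. The conormal lines of $\Delta$ extend to a line subbundle $\cN_i$ of the pullback of $\Omega^1_{\PP^n}$ to $C_i$. By transversality it is also a subbundle of the pullback of $\Omega^1_\Pi$. It is therefore the pullback of $\cO(-1,-1)$ under the conormal map $C_i\to\Pi\times\Pi^\vee$, and
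\begin{equation}\label{degree}
\deg\cN_i=-(d_i+d_i^*).
\end{equation}

Suppose that the general fiber over $D_i$ is semistable. A primitive integral vector $v$ as in Lemma \ref{conormal} is unique up to sign. Hence
\[
\tau_i\coloneqq\alpha(v)^{\otimes2}
\]
is a well defined section of $\cN_i^{\otimes2}$ outside a finite subset of $C_i$. Let $b\in D_i$ be any point with $u(b)=0$. The vector $v$ of each branch through $b$ lies in $I_b^\perp\subset I_b$. By Lemma \ref{local}(i), the form $\alpha(v)$ is holomorphic and nonzero at $b$. We conclude:
\begin{equation}\label{nozero}
\tau_i\text{ has neither zeros nor poles over }D_i\setminus B_1 .
\end{equation}

\begin{theo}\label{component}
Every irreducible component of $\Delta$ meets $B_1$ in a nonempty set of dimension at least $n-2$.
\end{theo}

\begin{proof}
Otherwise some $D_i$ is disjoint from $B_1$. Then $\cN_i^{\otimes2}$ is trivial by \eqref{nozero}, contrary to \eqref{degree}.
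\end{proof}

For the rest of the section assume that every point of $B_1\cap\Pi$ is an ordinary cusp of $D$. Near such a point $b$ choose coordinates with $D=\{x^3=y^2\}$. Let $\pi\colon\widetilde\Pi\to\Pi$ be the orbifold blowup of all these points with weights $(4,6)$. It is locally modelled on
\[
\bigl[\bigl((\CC^2\setminus0)\times\CC\bigr)/\CC^*\bigr]\longrightarrow\CC^2,\qquad
(x',y',s)\longmapsto(s^4x',s^6y'),
\]
where $\CC^*$ acts with weights $(4,6,-1)$. The exceptional curve $E=\{s=0\}$ is the stack $\PP(4,6)$. We have
\[
\cO(E)|_E=\cO_E(-1),\qquad E^2=-\tfrac1{24}.
\]
The strict transform of $D$ meets $E$ transversally in one point $\infty$, and $\Omega^1_E(\log\infty)=\cO_E(2)$.

\begin{lem}\label{cusp}
The local system $V$ has trivial monodromy around $E$. Let $\widetilde\cV$ be the quotient by $F^1$ of its canonical extension near $E$.
\begin{enumerate}
\item There is an exact sequence $0\to\pi^*\cV\to\widetilde\cV\to\cO(E)|_E\to0$.
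\item If $b\in D_i$, then $\tau_i$ has a simple pole at the point of $C_i$ over $b$.
\end{enumerate}
\end{lem}

\begin{proof}
The local fundamental group at $b$ is the braid group on three strands. Its standard generators act by transvections $T_1,T_2$, with vectors $v_1,v_2$. Since $u(b)>0$, the plane $P=\langle v_1,v_2\rangle=I_b^\perp$ is symplectic. Locally we thus have $V=P\oplus P^\perp$, with trivial monodromy on $P^\perp$. After rescaling $v_2$, the matrices on $P$ are
\[
T_1=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
T_2=\begin{pmatrix}1&0\\-c&1\end{pmatrix},\qquad c\neq0 .
\]
The braid relation forces $c=1$. Hence the central element $(T_1T_2)^3$ acts on $P$ by $-1$.

This element is represented by the loop $\phi\mapsto(e^{2i\phi}x,e^{3i\phi}y)$. A meridian of $E$ is its square, so it acts trivially. Moreover, the generic stabilizer $\mu_2$ of $E$ acts by $-1$ on $P$ and by $1$ on $P^\perp$. Over $E\setminus\infty$, the decomposition is therefore one of variations of Hodge structure.

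The summand $P^\perp$ has trivial monodromy, so it is constant. Let $\cO_E(m)$ be the canonical extension of the Hodge line bundle of $P$. The monodromy on $P\otimes\CC$ is irreducible, so this variation is not locally constant. Thus $m>0$, and the Kodaira--Spencer map
\[
\cO_E(m)\longrightarrow\cO_E(-m)\otimes\Omega^1_E(\log\infty)=\cO_E(2-m)
\]
is nonzero. It follows that $m=1$ and
\begin{equation}\label{split}
\widetilde\cV|_E=\cO_E(-1)\oplus\cO_E^{\,n-1}.
\end{equation}

The obstructions to extending this isomorphism to the infinitesimal neighborhoods of $E$ lie in the groups $H^1(E,\mathcal End(\widetilde\cV|_E)\otimes\cO_E(l))$ with $l\geq1$. These groups vanish. Hence
\[
\widetilde\cV\cong\cO(E)\oplus\cO^{\,n-1}
\]
on the formal neighborhood of $E$. By the theorem on formal functions, $\pi_*\widetilde\cV$ is locally free at $b$, and $\pi^*\pi_*\widetilde\cV\to\widetilde\cV$ is injective with cokernel $\cO(E)|_E$. By Lemma \ref{canonical}, $\pi_*\widetilde\cV$ agrees with $\cV|_\Pi$ away from $b$. Both are locally free, so they agree at $b$. This proves (i).

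The strict transform of $D$ is parametrized by $(1,1,s)$, and $s^2$ is a local coordinate on $C_i$. Its vector $v$ lies in $P$ and spans $W_0$ of the limit mixed Hodge structure at $\infty$. So it gives a section of $\widetilde\cV$ which spans the first summand of \eqref{split} at $s=0$.

The image of $\pi^*\cV$ in \eqref{split} is generated by global sections, hence is the second summand. As a section of $\pi^*\cV$, the form $\alpha(v)$ therefore has a pole of order one in $s$. Its square has a pole of order one in $s^2$.
\end{proof}

\begin{theo}\label{count}
Suppose that every point of $B_1\cap\Pi$ is an ordinary cusp of $D$. Then $B_1\cap\Pi$ consists of $24(n+1)$ points, of which exactly $2(d_i+d_i^*)$ lie on $D_i$. In particular, $d=\sum d_i$ and $d^*=\sum d_i^*$ satisfy
\[
d+d^*=12(n+1).
\]
\end{theo}

\begin{proof}
Let $\kappa$ be the number of points of $B_1\cap\Pi$. The bundles of Lemma \ref{cusp} glue with $\pi^*\cV$ to a vector bundle $\widetilde\cV$ on $\widetilde\Pi$. Each exceptional curve contributes
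\[
\ch_2\bigl(\cO(E)|_E\bigr)=\tfrac12E^2=-\tfrac1{48}.
\]
Since $\cV=\Omega^1_{\PP^n}$, we obtain
\[
\int_{\widetilde\Pi}\ch_2(\widetilde\cV)=\frac{n+1}{2}-\frac{\kappa}{48}.
\]

Choose a generically finite surjection to $\widetilde\Pi$ from a smooth projective surface on which the preimage of $D$ has normal crossings. Canonical extensions of variations with unipotent monodromy commute with pullback. By Lemmas \ref{canonical} and \ref{cusp}, the canonical extension of $V$ on this surface is thus an extension of the pullback of $\widetilde\cV$ by its dual. It has a logarithmic connection with nilpotent residues, so its rational Chern classes vanish \cite[App. B]{EV86}. Hence $2\ch_2(\widetilde\cV)=0$, which gives $\kappa=24(n+1)$.

Finally, by \eqref{nozero} and Lemma \ref{cusp}(ii), the number of these points on $D_i$ equals $-\deg\cN_i^{\otimes2}$. By \eqref{degree} this is $2(d_i+d_i^*)$. Summing over $i$ gives the last formula.
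\end{proof}

\begin{exam}
Let $S$ be a double plane branched over a general sextic, and consider the Beauville--Mukai system of its genus two curves. The discriminant is the dual of the sextic. It has degree $30$, class $6$ and $72$ cusps, in agreement with Theorem \ref{count} for $n=2$. The fibers over its remaining points are compactified Jacobians of nodal curves, and they are semistable. So the bound $\dim B_1\geq n-2$ is attained here.

For the intermediate Jacobian fibration of a general cubic fourfold \cite{LSV17} we have $n=5$, and the discriminant is the dual hypersurface. Its plane sections have degree $48$ and class $24$. Their sum is again $12(n+1)$.
\end{exam}

\begin{thebibliography}{KOS26}

\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein, and P. Deligne. Faisceaux pervers. \emph{Ast\'erisque}, 100, 1982.

\bibitem[Bot70]{Bot70} R. Bott. On a topological obstruction to integrability. In \emph{Global Analysis}, Proc. Sympos. Pure Math. 16, pages 127--131, 1970.

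\bibitem[DB81]{DB81} P. Du Bois. Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere. \emph{Bull. Soc. Math. France}, 109:41--81, 1981.

\bibitem[Del81]{Del81} P. Deligne. Le groupe fondamental du compl\'ement d'une courbe plane n'ayant que des points doubles ordinaires est ab\'elien. In \emph{S\'eminaire Bourbaki 1979/80}, Lecture Notes in Math. 842, pages 1--10, 1981.

\bibitem[DM96]{DM96} R. Donagi and E. Markman. Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles. In Lecture Notes in Math. 1620, pages 1--119, 1996.

\bibitem[EM26]{EM26} P. Engel and M. Mauri. Hyperk\"ahler SYZ conjecture. arXiv:2610.12277, 2026.

\bibitem[EV86]{EV86} H. Esnault and E. Viehweg. Logarithmic de Rham complexes and vanishing theorems. \emph{Invent. Math.}, 86:161--194, 1986.

\bibitem[EV02]{EV02} H. Esnault and E. Viehweg. Chern classes of Gauss--Manin bundles of weight 1 vanish. \emph{K-Theory}, 26:287--305, 2002.

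\bibitem[FL81]{FL81} W. Fulton and R. Lazarsfeld. Connectivity and its applications in algebraic geometry. In Lecture Notes in Math. 862, pages 26--92, 1981.

\bibitem[GK14]{GK14} C. Galati and A. L. Knutsen. On the existence of curves with $A_k$-singularities on K3 surfaces. \emph{Math. Res. Lett.}, 21:1069--1109, 2014.

\bibitem[GL80]{GL80} T. Gaffney and R. Lazarsfeld. On the ramification of branched coverings of $\PP^n$. \emph{Invent. Math.}, 59:53--58, 1980.

\bibitem[GP02]{GP02} M. Goresky and W. Pardon. Chern classes of automorphic vector bundles. \emph{Invent. Math.}, 147:561--612, 2002.

\bibitem[HL73]{HL73} H. Hamm and L\^e D. T. Un th\'eor\`eme de Zariski du type de Lefschetz. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 6, 1973.

\bibitem[HO09]{HO09} J.-M. Hwang and K. Oguiso. Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration. \emph{Amer. J. Math.}, 131:981--1007, 2009.

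\bibitem[Hwa08]{Hwa08} J.-M. Hwang. Base manifolds for fibrations of projective irreducible symplectic manifolds. \emph{Invent. Math.}, 174:625--644, 2008.

\bibitem[Kim26]{Kim26} Y.-J. Kim. Multiplicity of codimension 1 fibers in Lagrangian fibrations. arXiv:2603.27283, 2026.

\bibitem[Kol13]{Kol13} J. Koll\'ar. \emph{Singularities of the Minimal Model Program}. Cambridge University Press, 2013.

\bibitem[KOS26]{KOS26} Y.-J. Kim, K. Oguiso, and E. Shinder. Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations. arXiv:2608.10102, 2026.

\bibitem[KV26]{KV26} L. Kamenova and M. Verbitsky. Lagrangian fibrations on hyperk\"ahler manifolds have no multiple fibers in codimension one. arXiv:2609.14804, 2026.

\bibitem[LSV17]{LSV17} R. Laza, G. Sacc\`a, and C. Voisin. A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold. \emph{Acta Math.}, 218:55--135, 2017.

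\bibitem[Mat99]{Mat99} D. Matsushita. On fibre space structures of a projective irreducible symplectic manifold. \emph{Topology}, 38:79--83, 1999. Addendum, 40:431--432, 2001.

\bibitem[Mat00]{Mat00} D. Matsushita. Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds. \emph{Math. Res. Lett.}, 7:389--391, 2000.

\bibitem[Mat05]{Mat05} D. Matsushita. Higher direct images of dualizing sheaves of Lagrangian fibrations. \emph{Amer. J. Math.}, 127:243--259, 2005.

\bibitem[Mat16]{Mat16} D. Matsushita. On deformations of Lagrangian fibrations. In \emph{K3 Surfaces and Their Moduli}, Progr. Math. 315, pages 237--243, 2016.

\bibitem[Mum83]{Mum83} D. Mumford. Towards an enumerative geometry of the moduli space of curves. In \emph{Arithmetic and Geometry II}, Progr. Math. 36, pages 271--328, 1983.

\bibitem[OAI26]{OAI26} OpenAI. Projective-space bases of Lagrangian fibrations. Preprint, github.com/openai/math, 2026.

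\bibitem[Saw08]{Saw08} J. Sawon. On the discriminant locus of a Lagrangian fibration. \emph{Math. Ann.}, 341:201--221, 2008.

\bibitem[Saw22]{Saw22} J. Sawon. Singular fibres of very general Lagrangian fibrations. \emph{Commun. Contemp. Math.}, 24, 2022.

\bibitem[Sch73]{Sch73} W. Schmid. Variation of Hodge structure: the singularities of the period mapping. \emph{Invent. Math.}, 22:211--319, 1973.

\bibitem[Wie16]{Wie16} B. Wieneck. On polarization types of Lagrangian fibrations. \emph{Manuscripta Math.}, 151:305--327, 2016.

\end{thebibliography}

\end{document}
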